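# Local Projections Inference with High-Dimensional Lags: A Sharp Condition without Sparsity or Stationarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks when an impulse response can be estimated at the usual rate from a linear time series with unknown dynamics. For a fixed number of series with polynomially bounded coefficients, the answer depends on one number: the predictive information $\mathcal I_T$ that the past carries about the sample. I show that the median of ordinary local projections over a range of long lag lengths gives uniformly valid, $\sqrt T$-normal inference at horizon $h$ whenever $h(1+\mathcal I_T)^2\le T^{1-\eta}$ for some $\eta>0$. The regressions involve no selection and may have nearly as many controls as observations. A lower bound shows that no procedure can improve the exponent. The theory covers unit roots, cointegration, moving-average unit roots, fractional integration, state-space models with nearly $\sqrt T$ states, and lag coefficients that decay too slowly to be summable.

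## 1 Introduction

An impulse response traces the effect of a shock on future outcomes. The local projections (LP) method of Jordà (2005) estimates it by regressing a future outcome on the current impulse variable and on lags of the data. The lags serve to turn the impulse variable into a shock. Economic models seldom imply that a few lags suffice, so LP is in principle a high-dimensional regression even when there are few series.

Cha (2024) handles many controls in LP by double selection. That paper allows the sorted nuisance coefficients to decline like $j^{-\delta}$ with $\delta>1$. It maintains stationarity, short memory, and a lower bound on the eigenvalues of the Gram matrix. Simple processes violate such conditions. For the overdifferenced series $Y_t=\varepsilon_t-\varepsilon_{t-1}$, the autoregressive coefficients do not decay and the Gram matrix is asymptotically singular. With $p$ lags, the population LP coefficient at horizon one misses the response by $1/(p+2)$. Removing this bias takes $p\gg\sqrt T$ dense controls, which neither classical sieve theory nor sparse methods allow. This raises the question of which feature of the dynamics decides whether standard inference is possible.

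I show that this feature is the predictive information $\mathcal I_T$. For a stationary Gaussian series, it is twice the mutual information between the past and the next $T$ observations. The main result compares LP using about $P$ lags with an infeasible regression on the true shocks. For any $P\le T^{1-\eta}$ that is large relative to $h(1+\mathcal I_T)\log^2T$, the standardized difference is of order

$$\frac{\sqrt P}{T}+\frac{\sqrt h\,(1+\mathcal I_T)\log^2T}{P}.$$

The first term is the cost of estimating many lag coefficients, and it is always $o(T^{-1/2})$. The second is the combined cost of truncation, persistence, and near singularity. Since $P$ can be nearly $T$, standard inference is available up to the boundary $h\mathcal I_T^2\approx T$. Beyond that boundary I construct observationally equivalent processes whose responses differ by many standard errors.

As a consequence, one confidence interval is uniformly valid over nonexplosive state-space models of a given order with bounded parameters, including the boundaries of stationarity and invertibility. It remains valid under fractional integration and at horizons up to $T^{1-\eta}$. For lag coefficients of order $j^{-\delta}$, the required exponent falls from $\delta>1$ to $\delta>3/4$.

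The proof avoids showing that the sample Gram matrix of the data is close to its expectation, which can fail here. After a triangular change of coordinates, the lagged data equal the lagged shocks plus a perturbation whose size is governed by $\mathcal I_T$. A determinant identity shows that this perturbation can substantially affect only a small fraction of lag lengths. Taking a median removes those lag lengths.

The theory is asymptotic. It keeps the number of series fixed and requires shocks with all moments finite. It therefore does not nest the framework of Cha (2024), which permits more series than observations.

**Related Literature.** The classical theory of long autoregressions is due to Berk (1974) and Lewis and Reinsel (1985). It assumes summable coefficients and $p^3/T\to0$. Saikkonen and Lütkepohl (1996) add cointegration, and Gonçalves and Kilian (2007) add conditional heteroskedasticity. Poskitt (2007) studies autoregressive approximation of stationary fractional and noninvertible processes.

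The closest work on LP concerns uniform inference. Montiel Olea and Plagborg-Møller (2021) obtain uniformity over persistence and horizons in a class of finite-order vector autoregressions (VARs). The change of coordinates used below extends their lag-augmentation argument. Xu (2026) allows infinite autoregressive order. Montiel Olea, Plagborg-Møller, Qian, and Wolf (2024) allow moving-average terms that vanish faster than $T^{-1/4}$. Guo, Wang, and Xu (2026) improve efficiency in finite-order models. These results start from an autoregressive representation, which is unavailable at a moving-average unit root. Adamek, Smeekes, and Wilms (2024) and Gao, Liu, and Peng (2026) study LP with many series. To my knowledge, no earlier result covers the processes above together or identifies the boundary for inference.

Mikusheva and Sølvsten (2025) show that least squares with many weakly exogenous regressors can be badly biased. The present results show that this bias is negligible at most lag lengths when the regressors are consecutive lags and $\mathcal I_T$ is moderate. The term predictive information comes from Bialek, Nemenman, and Tishby (2001). Sharan, Kakade, Liang, and Valiant (2018) use the chain rule for this quantity to bound the population loss from predicting with a short window. I adapt their idea to sample Gram matrices. Related determinant arguments go back to Lai and Wei (1982).

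Section 2 describes the method, Section 3 states the theory, and Section 4 concludes. All proofs are in the appendices.

## 2 Method Overview

Let $Y_t\in\mathbb R^d$, with $d$ fixed, follow

$$Y_t=\mu_t+Y_t^*,\qquad Y_t^*=\sum_{j=0}^{t-1}\Psi_j\varepsilon_{t-j}+Y_t^0,\qquad t=1,\dots,T. \tag{2.1}$$

The shocks $\varepsilon_t$ are white noise with identity covariance, and $\Psi_0$ is lower triangular with positive diagonal. The term $Y_t^0$ is any square-summable linear combination of $\varepsilon_0,\varepsilon_{-1},\dots$ with nonrandom coefficients. This accommodates both stationary and nonstationary starts. The term $\mu_t$ collects trends and similar components. Everything may depend on $T$.

Fix coordinates $a$ and $b$. Write $x_t=Y_{t,a}$, $y_t=Y_{t,b}$, and $r_t=(Y_{t,1},\dots,Y_{t,a-1})'$. The shock of interest is $v_t=\varepsilon_{t,a}$, and the target at horizon $h\ge1$ is

$$\beta_h=(\Psi_h)_{ba}/(\Psi_0)_{aa}.$$

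Define $\sigma_h>0$ and a unit-variance error $u_t$ by

$$\sigma_hu_t=\frac1{(\Psi_0)_{aa}}\Big[\sum_{c>a}(\Psi_h)_{bc}\,\varepsilon_{t,c}+\sum_{i=1}^h(\Psi_{h-i}\varepsilon_{t+i})_b\Big].$$

The usual LP standard error is of order $\sigma_h/\sqrt T$.

### 2.1 Applications

**Recursive identification.** The parameter $\beta_h$ is the recursively identified response with a unit impact normalization. For stationary data written in Wold form, it is the common estimand of LP and VARs with infinitely many lags (Plagborg-Møller and Wolf, 2021).

**Observed shocks.** An observed shock series is ordered first, so that $a=1$. It may be contaminated by a distributed lag of the data of infinite order. The lagged controls remove this contamination.

### 2.2 Estimation Procedures

Choose an integer $P$ and set $n=T-2P-h$. For each $p\in\{P+1,\dots,2P\}$, consider

$$y_{t+h}=\text{constant}+\beta x_t+r_t'\delta_0+\sum_{\ell=1}^pY_{t-\ell}'\delta_\ell+\text{error},\qquad t=p+1,\dots,p+n. \tag{2.2}$$

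**Algorithm 1 (Median LP).**

1. Estimate (2.2) by least squares, and call the coefficient on $x_t$ $\hat\beta_{h,p}$. Also regress $x_t$ on the other regressors in (2.2).
2. Let $\hat\sigma_p$ be the root mean square of the first regression's residuals divided by that of the second's.
3. Divide each residual series by its root mean square and clip it to $[-\log T,\log T]$. Let $\hat\zeta_t$ be the product of the two clipped series. Compute
$$\hat\Omega_p=\sum_{|\ell|<\log T}\Big(1-\frac{|\ell|}{\log T}\Big)\frac1n\sum_t\hat\zeta_t\hat\zeta_{t+|\ell|}.$$
4. Let $\hat\beta_h$ and $\hat\omega_h$ be the medians over $p$ of $\hat\beta_{h,p}$ and $\hat\sigma_p\hat\Omega_p^{1/2}$. Report the interval $\hat\beta_h\pm z_{1-\alpha/2}\,\hat\omega_h/\sqrt T$.

**Remark 1.** The algorithm includes one safeguard. Let $\hat G$ be the sample covariance matrix of the stacked vectors $(Y_\tau',\dots,Y_{\tau+2P+h}')'$, $\tau\le n$. If its least eigenvalue is below $T^{-\log T}$, set $\lambda=T^{-\log T}$. Otherwise set $\lambda=0$. Every regression adds $n\lambda$ times the sum of squared slopes to its objective. The estimator is thus ordinary least squares unless the design is numerically singular.

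## 3 Theory

**Notations.** I write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm. The letter $C$ denotes a constant that may change between occurrences. Every limit holds along any sequence of processes, horizons, and values of $P$ that satisfies the assumptions with fixed constants. The results are therefore uniform.

### 3.1 Assumptions

**Assumption 1 (Shocks).** The process $\varepsilon_t$ is strictly stationary and serially uncorrelated, with mean zero, identity covariance, and finite moments. For each $r\ge3$,

$$\sum_{t_2,\dots,t_r}\big(1+\max_i|t_i|\big)\max_{c_1,\dots,c_r}\big|\operatorname{cum}(\varepsilon_{0,c_1},\varepsilon_{t_2,c_2},\dots,\varepsilon_{t_r,c_r})\big|\le C_r.$$

This is a standard cumulant condition (Brillinger, 1981). It allows conditional heteroskedasticity and does not require martingale differences. It restricts only the shocks, so the data may have long memory.

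Define $\Pi_j$ by the formal power series $\Pi(z)=\sum_j\Pi_jz^j=\Psi(z)^{-1}$, where $\Psi(z)=\sum_j\Psi_jz^j$.

**Assumption 2 (Polynomial growth).** For a fixed integer $C_0$:

(a) $\|\Psi_j\|$, $\|\Pi_j\|$, and $E\|Y_t^*\|^2$ are at most $T^{C_0}$ for $j<T$ and $t\le T$.

(b) $E\|\mu_t\|^2\le T^{C_0}$, and $\mu_t=\sum_{i=1}^{C_0}c_i\mu_{t-i}$ for $t>C_0$, with scalar coefficients $c_i$.

Part (a) lets the eigenvalues of the Gram matrix vanish or diverge at any polynomial rate. Part (b) allows polynomial trends and seasonal terms, which need not be included in (2.2).

Let $\Gamma_w$ be the average of $\operatorname{Var}\big((Y_\tau^{*\prime},\dots,Y_{\tau+w-1}^{*\prime})'\big)$ over $\tau=1,\dots,T-w+1$. The *predictive information* is

$$\mathcal I_T=\max_{1\le w\le T}\big\{\log\det\Gamma_w-w\log\det(\Psi_0\Psi_0')\big\}.$$

It is nonnegative and invariant to nonsingular linear transformations of $Y_t$. For a stationary series it equals $\sum_{j=0}^{T-1}\log\{\det\Sigma_j/\det(\Psi_0\Psi_0')\}$, where $\Sigma_j$ is the one-step forecast error covariance based on $j$ lags.

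**Assumption 3 (Rates).** For some fixed $\eta>0$,

$$P\le T^{1-\eta},\qquad \frac{\sqrt{hT}\,(1+\mathcal I_T)\log^2T}{P}\to0.$$

The choice $P=\lfloor T^{1-\eta}\rfloor$ satisfies Assumption 3 for all processes and horizons with

$$h(1+\mathcal I_T)^2\le T^{1-3\eta}. \tag{3.1}$$

There is no need to estimate $\mathcal I_T$. The next result bounds it in leading cases.

**Proposition 3.1.**

(a) *State-space models.* Let $Y_t^*=Fs_t+\Psi_0\varepsilon_t$ and $s_{t+1}=As_t+B\varepsilon_t$, where $s_t\in\mathbb R^k$ and $s_1$ is linear in the presample shocks. Under Assumption 2(a), $\mathcal I_T\le Ck\log T$. Assumption 2(a) holds automatically if:

- $k$ and the norms of $A,B,F,\Psi_0,\Psi_0^{-1}$ are bounded;
- $E\|s_1\|^2\le T^C$;
- both $A$ and $A-B\Psi_0^{-1}F$ have spectral radius at most one.

(b) *Slow decay.* Let $Y_t^*=\sum_{j\ge0}\Psi_j\varepsilon_{t-j}$, with $\Psi(z)$ and $\Pi(z)$ analytic and bounded on the open unit disc. Suppose that either $\sum_{j>m}\|\Psi_j\|^2$ or $\sum_{j>m}\|\Pi_j\|^2$ is $O(m^{1-2\delta})$, where $1/2<\delta<1$. Then $\mathcal I_T\le CT^{2-2\delta}$.

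(c) *Fractional integration.* Let $X_t$ satisfy (2.1) and Assumption 2 with $\mu_t=0$. Form $Y_t$ by applying $(1-L)^{-\nu_c}$ to coordinate $c$ of $X_t1\{t\ge1\}$, where $L$ is the lag operator and $|\nu_c|\le C$. Then $Y_t$ satisfies Assumption 2 with a larger $C_0$, and $\mathcal I_T(Y)\le C\{\mathcal I_T(X)+\log^3T\}$.

*Proof.* See Appendix F. ∎

Part (a) permits repeated unit roots, cointegration, nearly cancelling roots, and moving-average roots on or near the unit circle. For fixed $k$, condition (3.1) holds at every horizon $h\le T^{1-4\eta}$. By part (c), it continues to hold after fractional integration. At fixed horizons, and with $\eta$ small enough, it allows $k\le T^{\kappa}$ for any $\kappa<1/2$ in part (a) and any $\delta>3/4$ in part (b).

### 3.2 Inference

**Theorem 3.1 (Error bound).** Suppose Assumptions 1 and 2 hold, $P\le T^{1-\eta}$, and $h(1+\mathcal I_T)\log^2T/P\to0$. Then

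$$\frac{\hat\beta_h-\beta_h}{\sigma_h}=\frac1T\sum_{t=1}^Tv_tu_t+O_p\left(\frac{\sqrt P}{T}+\frac{\sqrt h\,(1+\mathcal I_T)\log^2T}{P}\right).$$

The same holds for $\hat\beta_{h,p}$ when $p$ is drawn uniformly from $\{P+1,\dots,2P\}$, independently of the data.

*Proof.* See Appendix B. ∎

Let $\zeta_t=v_tu_t$ and $\Omega_h=\sum_\ell\operatorname{Cov}(\zeta_0,\zeta_\ell)$. If the shocks are independent across dates and coordinates, then $\Omega_h=1$.

**Theorem 3.2 (Asymptotic normality).** Suppose Assumptions 1–3 hold and $\Omega_h$ is bounded away from zero. Then

$$\frac{\sqrt T(\hat\beta_h-\beta_h)}{\sigma_h\Omega_h^{1/2}}\xrightarrow{d}N(0,1).$$

*Proof.* See Appendix C. ∎

**Theorem 3.3 (Standard errors and coverage).** Under the conditions of Theorem 3.2, $\hat\omega_h/(\sigma_h\Omega_h^{1/2})\xrightarrow{p}1$, and the coverage of the interval in Algorithm 1 tends to $1-\alpha$. Moreover, if $\mathrm{cov}_p$ is the coverage of the interval built from the single lag length $p$, then

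$$\frac1P\sum_{p=P+1}^{2P}|\mathrm{cov}_p-(1-\alpha)|\to0.$$

*Proof.* See Appendix D. ∎

Ordinary LP is therefore valid at all but a vanishing fraction of these lag lengths. The exceptional set may depend on the process, which is why Algorithm 1 takes a median. I do not claim validity at every prescribed lag length.

### 3.3 Sharpness

**Theorem 3.4 (Lower bound).** There is an absolute constant $C_*$ with the following property. Let $1\le h<T$ and $I\ge C_*\log T$. There exist two scalar Gaussian processes satisfying Assumptions 1 and 2 with $C_0=3$, both with $\mathcal I_T\le I$ and $h/2\le\sigma_h^2\le h$, such that:

(i) $(Y_1,\dots,Y_T)$ has the same distribution under both;

(ii) their values of $\beta_h$ differ by at least $\min\{1,hI/T\}/24$.

*Proof.* See Appendix E. ∎

An interval with coverage $1-\alpha$ under both processes contains both values with probability at least $1-2\alpha$. Measured in units of $\sigma_h/\sqrt T$, its length is then at least

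$$\tfrac1{24}\min\big\{\sqrt{T/h},\ I\sqrt{h/T}\big\}.$$

Hence, if $h=o(T)$ and $hI^2/T\to\infty$, no procedure attains the usual rate over the class $\mathcal I_T\le I$. Condition (3.1) is sharp for this class up to an arbitrarily small power of $T$. The construction hides a small coefficient at a remote lag, a device familiar from Sims (1972) and Faust (1999). Appendix E also shows that $\sqrt T$ inference is impossible over the class in Proposition 3.1(b) when $\delta<3/4$.

## 4 Conclusion

For linear systems of fixed dimension, predictive information can take the place of sparsity, stationarity, and eigenvalue bounds in the theory of LP. Standard inference at horizon $h$ is possible when $\mathcal I_T$ is polynomially smaller than $\sqrt{T/h}$. It is impossible uniformly when $\mathcal I_T$ may be much larger. Least squares with many lags, combined by a median, reaches this boundary. The corresponding boundary for a growing number of series, and the finite-sample choice of $P$, are not addressed here.

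## Appendix A. Auxiliary results

### A.1 Notation

Put $J=1+\mathcal I_T$, $\Lambda=\log^2T$, $w=2P+h+1$, and $D=dw$. Throughout the appendices, $p$ is uniform on $\{P+1,\dots,2P\}$ and independent of the data. The symbol $O_p$ refers to their joint law. Markov's inequality gives two facts:

- If the average over $p$ of nonnegative variables is $O_p(r)$, so is their value at the random $p$.
- For any variables $X_p$ and any $x>0$, $\Pr(|\operatorname{median}_pX_p|>x)\le2\Pr(|X_p|>x)$.

By the second fact, it suffices to prove each approximation for random $p$.

Stack $Y_\tau,\dots,Y_{\tau+w-1}$ in a vector whose coordinate $di+c$ is $Y_{\tau+i,c}$. In regression (2.2), row $\tau\le n$ corresponds to date $t=\tau+p$. The variable $x_t$ is coordinate $k_p=dp+a$, and the controls are the coordinates below $k_p$. Let $S_p$ be the projection onto those coordinates. Let $B_p=\{k_p,\dots,d(p+h+1)\}$. Each coordinate belongs to at most $h+1$ of the sets $B_p$.

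Let $\boldsymbol\Psi$ be the $D\times D$ lower triangular matrix with blocks $\Psi_{i-i'}$. On coordinates at or above $k_p$, its row for $y_{t+h}$ equals

$$(\Psi_0)_{aa}(\beta_h\phi+\sigma_h\psi)'.$$

Here $\phi=e_{k_p}$ is a coordinate vector and $\psi$ is a unit vector supported on $B_p\setminus\{k_p\}$. Thus $1\le\|\psi\|_1\le C\sqrt h$.

List the shocks as scalars, $\xi_{dt+c}=\varepsilon_{t,c}$. Let $\Xi$ be the $n\times D$ matrix with entries $\Xi_{\tau j}=\xi_{d\tau+j}$. Then $\Xi\phi=(v_t)$ and $\Xi\psi=(u_t)$. Put

$$G_0=\Xi'\Xi/n,\qquad\Delta=G_0-I.$$

By (2.1), the stacked vector of $Y^*$ equals $\boldsymbol\Psi(\Xi_\tau+Z_\tau)$, where $Z_\tau$ is linear in $\{\xi_s:s\le d\tau\}$. Let $V$ be the average over $\tau$ of $E[Z_\tau Z_\tau']$. Then $\Gamma_w=\boldsymbol\Psi(I+V)\boldsymbol\Psi'$. The same construction applies to every window length, so

$$\mathcal I_T=\max_w\log\det(I+V). \tag{A.1}$$

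Under Assumption 2, the norms of $\boldsymbol\Psi$, $\boldsymbol\Psi^{-1}$, and $V$ are at most $T^C$.

Suppose $Z_\tau$ is a sum of $m$ terms with average second-moment matrices $V_1,\dots,V_m$. Then $V\preceq m\sum_iV_i$. Subadditivity of $\log\det(I+\cdot)$ on positive semidefinite matrices gives

$$\log\det(I+V)\le m\sum_i\log\det(I+V_i). \tag{A.2}$$

Each summand is at most $\operatorname{tr}V_i$ and at most $\operatorname{rank}(V_i)\log(1+\|V_i\|)$. These bounds also hold for sample second moments.

For positive definite $G$, let $\gamma_f^G$ minimize $g'Gg$ over $g\in f+\operatorname{range}(S_p)$. Define the Schur complement form

$$\Phi_G(f,\tilde f)=(\gamma_f^G)'G\gamma_{\tilde f}^G.$$

When $G$ is a Gram matrix, this is the covariance of two residuals from regressions on the controls. I abbreviate $\gamma_f=\gamma_f^{G_0}$.

### A.2 Perturbation across lag lengths

**Lemma 1 (Chain rule).** Let $0\prec G\preceq\tilde G$ not depend on $p$, and put $M=\log(\det\tilde G/\det G)$. There are $\iota_p^0,\iota_p\ge0$, with averages over $p$ at most $M/P$ and $(h+1)M/P$, such that for $f\in\{\phi,\psi\}$,

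$$e^{-\iota_p}\Phi_{\tilde G}(f,f)\le\Phi_G(f,f)\le\Phi_{\tilde G}(f,f),$$

$$|\Phi_{\tilde G}(\phi,\psi)-\Phi_G(\phi,\psi)|^2\le\iota_p^0\,\iota_p\,\Phi_{\tilde G}(\phi,\phi)\,\Phi_{\tilde G}(\psi,\psi).$$

*Proof.* Let $\pi_j(G)$ be the minimum of $g'Gg$ over $g\in e_j+\operatorname{span}(e_1,\dots,e_{j-1})$. These Cholesky pivots are monotone in $G$ and multiply to $\det G$. Hence the numbers $m_j=\log\{\pi_j(\tilde G)/\pi_j(G)\}$ are nonnegative and sum to $M$. Take $\iota_p^0=m_{k_p}$ and $\iota_p=\sum_{j\in B_p}m_j$. The bounds on the averages follow.

On vectors supported in $B_p$, we have $\Phi_G\preceq\Phi_{\tilde G}$, and the ratio of their determinants is $e^{-\iota_p}$. Every relative eigenvalue therefore lies in $[e^{-\iota_p},1]$. This proves the first display.

The difference $\Phi_{\tilde G}-\Phi_G$ is positive semidefinite. Its value at $(\phi,\phi)$ is $(1-e^{-\iota^0_p})\Phi_{\tilde G}(\phi,\phi)$, and its value at $(\psi,\psi)$ is at most $\iota_p\Phi_{\tilde G}(\psi,\psi)$. Cauchy–Schwarz gives the second display. ∎

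**Lemma 2 (Perturbation).** Let $G_1=G_0+H+N+R$ be positive definite. Suppose the matrices are symmetric and do not depend on $p$, and that $N\succeq0$. Suppose also that $\|\Delta\|=o_p(1)$, $hJ\Lambda/P\to0$, and

$$\|H\|_F^2+\operatorname{tr}N+\operatorname{rank}R=O_p(J),\qquad\log(\|G_1\|+\|G_1^{-1}\|)=O_p(\Lambda).$$

Then, for $f\in\{\phi,\psi\}$,

$$\Phi_{G_1}(\phi,\psi)=\Phi_{G_0}(\phi,\psi)+\gamma_\phi'H\gamma_\psi+O_p(\sqrt h\,J\Lambda/P),$$

$$\Phi_{G_1}(f,f)=\Phi_{G_0}(f,f)+O_p\big(\sqrt{hJ\Lambda/P}\big).$$

*Proof.* Work on the event $\|\Delta\|\le1/4$.

*Step 1: orthogonality across lag lengths.* For lag length $p$, the vector $\gamma_f$ has bounded norm and is $G_0$-orthogonal to every vector supported below $k_p$. The vectors $\gamma_\phi$ for distinct $p$ are therefore $G_0$-orthogonal. So are the vectors $\gamma_\psi$ for lag lengths at least $h+1$ apart. Bessel's inequality gives

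$$\sum_p\gamma_\phi\gamma_\phi'\preceq CI,\qquad\sum_p\gamma_\psi\gamma_\psi'\preceq ChI.$$

Hence, for any matrix $A$ not depending on $p$,

$$\sum_p\|A\gamma_\phi\|^2\le C\|A\|_F^2,\quad\sum_p\|A\gamma_\psi\|^2\le Ch\|A\|_F^2,\quad\sum_p|\gamma_\phi'A\gamma_\psi|\le C\sqrt h\,\|A\|_*. \tag{A.3}$$

The last bound follows from a singular value decomposition and Cauchy–Schwarz.

*Step 2: small eigenvalues.* Split $H=H_1+H_2$ and $N=N_1+N_2$ spectrally, where $H_1$ and $N_1$ retain the eigenvalues of modulus at most $1/8$. Put $A=H_1+N_1$ and $G_2=G_0+A$. The eigenvalues of $G_2$ lie in $[1/2,3/2]$. Moreover,

$$\operatorname{rank}H_2\le64\|H\|_F^2,\quad\|H_2\|_*\le8\|H\|_F^2,\quad\operatorname{rank}N_2\le8\operatorname{tr}N,\quad\|N_1\|_F^2\le\operatorname{tr}N.$$

Thus $\|A\|_F^2$, $\|A-H\|_*$, and $\operatorname{rank}(G_1-G_2)$ are all $O_p(J)$.

Since $S_pG_0\gamma_f=0$, the Schur complement formula gives

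$$\Phi_{G_2}(f,\tilde f)=\Phi_{G_0}(f,\tilde f)+\gamma_f'A\gamma_{\tilde f}-(A\gamma_f)'(S_pG_2S_p)^+(A\gamma_{\tilde f}).$$

The pseudoinverse has norm at most two. By (A.3), both conclusions of the lemma hold with $G_2$ in place of $G_1$.

*Step 3: the low-rank remainder.* Let $G_3=G_2+(G_1-G_2)_+$, where the subscript denotes the positive spectral part. For $i=1,2$, the matrix $G_3-G_i$ is positive semidefinite with rank $O_p(J)$. Hence

$$\log(\det G_3/\det G_i)\le\operatorname{rank}(G_3-G_i)\log(\|G_3\|\|G_i^{-1}\|)=O_p(J\Lambda).$$

Apply Lemma 1 to both pairs $(G_i,G_3)$. In each case $\iota_p^0=O_p(J\Lambda/P)$ and $\iota_p=O_p(hJ\Lambda/P)=o_p(1)$. The pair $(G_2,G_3)$ shows that $\Phi_{G_3}(f,f)=O_p(1)$. Consequently $\Phi_{G_1}-\Phi_{G_2}$ is $O_p(\sqrt hJ\Lambda/P)$ at $(\phi,\psi)$ and $O_p(hJ\Lambda/P)$ at $(f,f)$. ∎

### A.3 Moment bounds

This subsection uses Assumption 1 and $h\le P\le T^{1-\eta}$. Write

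$$\Delta_{jj'}=\frac1n\sum_{t\in\{d,2d,\dots,nd\}}\big(\xi_{t+j}\xi_{t+j'}-1\{j=j'\}\big).$$

Call this a *factor*. Its two variables $\xi$ are its *legs*, and their subscripts are their *positions*. A *chain* is a product $\Delta_{j_0j_1}\Delta_{j_1j_2}\cdots$, summed over inner indices. Once one end index is fixed, the leg positions determine all the summation indices. The difference between the end indices is a signed sum of the leg positions.

By the moment–cumulant formula, the expectation of a product of factors and additional legs is a sum over partitions of the legs into blocks. Each partition contributes a product of cumulants. Singleton blocks contribute zero. Centering removes every partition in which the two legs of one factor form a block by themselves.

Describe a block by the position of its first leg, called its *location*, and by the *offsets* $o$ of its other legs. Assumption 1 bounds its cumulant by $\kappa_r(o)$, where

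$$\sum_o(1+\max|o|)\,\kappa_r(o)\le C.$$

A block of size two has offset zero, because $\xi$ is white noise. To bound a moment, it therefore suffices to fix a partition and offsets, count the admissible locations, and multiply by $1/n$ for each factor. Constants may depend on the number of factors.

**Lemma 3 (Regression on the true shocks).** We have $\|\Delta\|=O_p(T^{-\eta/3})$, $\|\Delta\phi\|=O_p(\sqrt{P/T})$, and

$$\Phi_{G_0}(\phi,\psi)=\phi'\Delta\psi+O_p(\sqrt P/T).$$

*Proof.* Consider $2q$ factors and a partition with $m\le2q$ blocks. Form the graph whose vertices are the blocks and whose edges are the factors. Each component has at least two edges, by the exclusions above. The number $c$ of components is thus at most $q$.

One location in each component has $O(T)$ possible values. Each further location, reached along a spanning tree, has $O(P)$ values. The count is therefore at most

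$$CT^cP^{m-c}\le CT^qP^{m-q}. \tag{A.4}$$

Fixing one index gives $E\operatorname{tr}\Delta^{2q}\le CD(P/T)^q$ and $E\|\Delta\phi\|^2\le CP/T$. Taking $q$ large proves the first two claims.

When $\|\Delta\|<1$, the normal equations give

$$\gamma_f=\sum_{q\ge0}(-S_p\Delta)^qf,\qquad f\in\{\phi,\psi\}. \tag{A.5}$$

It follows that

$$\Phi_{G_0}(\phi,\psi)=\sum_{q\ge1}(-1)^{q-1}\sum_\ell\psi_\ell U_\ell^{(q)},\qquad U_\ell^{(q)}=\phi'\Delta(S_p\Delta)^{q-1}e_\ell.$$

The terms with $q>6/\eta$ total $O_p(T^{-2})$.

Fix $p$, $q$, and $\ell>k_p$. I claim that

$$\sum_{\ell'}\big|E[U_\ell^{(q)}U_{\ell'}^{(q)}]\big|\le CP^{q-1}/T^q.$$

For partitions with $m<2q$, this follows from (A.4). If $m=2q$, every block is a pair and all offsets vanish. The difference $\ell-k_p$ is then a linear form in the spanning-tree increments. Since $\ell-k_p\ne0$, either there is no admissible configuration or this form is nonzero. In the second case it determines one increment, which removes a factor $P$ from (A.4). This proves the claim.

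Using $|\psi_\ell\psi_{\ell'}|\le(\psi_\ell^2+\psi_{\ell'}^2)/2$, each term with $q\ge2$ has second moment at most $CP/T^2$. ∎

**Lemma 4 (The first-order term).** Let $K$ be nonrandom, with $\sum_{t,s,j}K(t,s,j)^2\le CnJ$. Define

$$Q_{ij}=\frac1n\sum_{t\in\{d,\dots,nd\}}\ \sum_{s\le t}K(t,s,j)\,\xi_{t+i}\,\xi_s.$$

Then $\gamma_\phi'(Q+Q')\gamma_\psi=O_p\big(\sqrt{hJ/(PT)}\big)$.

*Proof.* Cauchy–Schwarz and Lemma 3 give $\|Q\|=O_p(\sqrt J)$. We may thus truncate both series (A.5) at a fixed order. Fix $p$, orders $q,q'\ge0$, and $\ell,\ell'\in B_p$. Then

$$F_{\ell\ell'}:=[(S_p\Delta)^qe_\ell]'\,Q\,(S_p\Delta)^{q'}e_{\ell'}=\frac1n\sum_{t,s,j}K(t,s,j)X_{tsj},$$

where

$$X_{tsj}=\xi_s\sum_i\xi_{t+i}\,[(S_p\Delta)^q]_{i\ell}\;[(S_p\Delta)^{q'}]_{j\ell'}.$$

We need to bound $\sum_{\ell'}\psi_{\ell'}F_{k_p\ell'}$ and $\sum_\ell\psi_\ell F_{\ell k_p}$.

*Case $q'\ge1$.* Here $j<k_p\le\ell'$. Fix $(t,s,j)$ and consider the row sum

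$$\sum_{\tilde t,\tilde s,\tilde j}\big|E[X_{tsj}X_{\tilde t\tilde s\tilde j}]\big|.$$

There are $r=2(q+q')$ factors and four further legs, so a partition has $m\le r+2$ blocks. The leg positions determine every summation index. Each block contains a leg other than $\xi_{\tilde s}$, so each location has $O(T)$ possible values.

The locations obey three constraints:

1. The leg $\xi_s$ has position $s$.
2. The position of $\xi_{t+i}$, minus that of $\xi_s$, plus the end difference $\ell-i$ of the first chain, equals $t+\ell-s$. This number exceeds $P$.
3. The end difference of the second chain equals $\ell'-j>0$.

The left sides of constraints 2 and 3 are sums of leg positions with coefficients $\pm1$ that add to zero. They use disjoint sets of legs, which together are all the legs of $X_{tsj}$.

Let $L_2$ and $L_3$ be their linear parts as functions of the locations, and let $\varrho$ be the rank of $(L_2,L_3)$. Constraint 1 is linearly independent of them, since its coefficients add to one. For fixed offsets, the weighted count is therefore at most $CT^{m-r-1-\varrho}$. There are three possibilities.

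- If $m\le r$, the contribution is at most $C/T$.
- If $m=r+1$, it is at most $C/T$ unless $L_2=0$. In that event, constraint 2 forces an offset of size at least $P/C$. Such offsets have total cumulant mass at most $C/P$, so the contribution is at most $C/P$.
- If $m=r+2$, all blocks are pairs and the offsets vanish. Admissibility then requires $L_2\ne0$ and $L_3\ne0$. The contribution is at most $C/T$ unless these forms are proportional.

Suppose that $m=r+2$ and the forms are proportional. A block with a nonzero coefficient in one form has a nonzero coefficient in the other. It thus contains one leg from each sum, so $L_2=\pm L_3$. Both right sides are positive, and hence

$$t-s+j=\ell'-\ell. \tag{A.6}$$

Call triples satisfying (A.6) *exceptional*. Every other triple has row sum at most $C/P$.

Now restrict both triples to be exceptional, so that $\tilde j\le d(h+1)$. In the proportional case, no block joins a leg of $X_{tsj}$ to a leg of $X_{\tilde t\tilde s\tilde j}$, because that block would enter exactly one of $L_2,L_3$. The positive number $\ell'-\tilde j$ is then a nonzero linear form in the locations belonging to $X_{\tilde t\tilde s\tilde j}$. It takes $O(h)$ values. Together with constraints 1 and 3, this bounds the contribution by $Ch/T$. The restricted row sum is thus at most $Ch/P$.

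Let $K_{\ell'-\ell}$ be the restriction of $K$ to the exceptional triples. A symmetric matrix has norm at most its largest absolute row sum. Applying this separately to the two parts of $K$ gives

$$(E F_{\ell\ell'}^2)^{1/2}\le\frac C{n\sqrt P}\big(\|K\|_F+\sqrt h\,\|K_{\ell'-\ell}\|_F\big).$$

The exceptional sets are disjoint for different values of $\ell'-\ell$. Since $\|\psi\|_1\le C\sqrt h$ and $\|\psi\|=1$, each of the two weighted sums has root mean square at most

$$\frac{C\sqrt h\,\|K\|_F}{n\sqrt P}\le C\sqrt{\frac{hJ}{PT}}.$$

*Case $q'=0$.* Now $j=\tilde j=\ell'$, and only constraints 1 and 2 are present. If $m\le r+1$, constraint 1 bounds the weighted count by $C$. If $m=r+2$, then $L_2\ne0$ and the same bound holds. Thus

$$E F_{\ell\ell'}^2\le C\nu_{\ell'}/n,\qquad\nu_j=n^{-1}\sum_{t,s}K(t,s,j)^2.$$

The two weighted sums have second moments at most $C\sum_{j\in B_p}\nu_j/n$ and $Ch\nu_{k_p}/n$. Since $\sum_j\nu_j\le CJ$, both average over $p$ to at most $ChJ/(PT)$. ∎

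**Lemma 5 (Scores).** A joint cumulant of fixed order of variables $v_t$ and $u_t$, at arbitrary dates, is bounded by $C$. It is bounded by $C/g$ if two of the variables involve shocks separated by at least $g$ positions. Also,

$$\sum_\ell(1+|\ell|)\,|\operatorname{Cov}(\zeta_0,\zeta_\ell)|\le C.$$

*Proof.* Each variable is a linear combination of the $\xi_s$ with coefficients of unit norm. For fixed offsets, Cauchy–Schwarz bounds the sum of the coefficient products by one. Summing $\kappa_r$ gives the first claim. A separation of $g$ forces an offset of at least $g/2$, which gives the second.

For $\ell\ge0$, we have $E[v_0u_\ell]=0$. Hence

$$\operatorname{Cov}(\zeta_0,\zeta_\ell)=1\{\ell=0\}+\operatorname{cum}(v_0,u_0,v_\ell,u_\ell).$$

The cumulant is at most $\sum_{o,o'}\kappa_4(o,d\ell,o')$ in absolute value. ∎

## Appendix B. Proof of Theorem 3.1

Demean the columns of the $n\times D$ matrix of stacked observations, and append the $D$ rows $\sqrt{n\lambda}\,I$. Least squares on this matrix reproduces the regressions in Algorithm 1 and Remark 1. Multiply it on the right by $(\boldsymbol\Psi')^{-1}$ and call the result $W$. Put

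$$G_1=W'W/n=\boldsymbol\Psi^{-1}(\hat G+\lambda I)(\boldsymbol\Psi')^{-1}.$$

Because $\boldsymbol\Psi$ is triangular, this transformation preserves the span of the controls for every $p$. The Frisch–Waugh–Lovell theorem gives

$$\frac{\hat\beta_{h,p}-\beta_h}{\sigma_h}=\frac{\Phi_{G_1}(\phi,\psi)}{\Phi_{G_1}(\phi,\phi)}. \tag{B.1}$$

Remark 1 ensures $\hat G+\lambda I\succeq e^{-\Lambda}I$. With Assumption 2, this yields $\log(\|G_1\|+\|G_1^{-1}\|)=O_p(\Lambda)$.

Let $\mathcal P$ project onto the eigenvectors of $V$ with eigenvalue at most one. By (A.1),

$$\operatorname{tr}(\mathcal PV)\le\mathcal I_T/\log2,\qquad\operatorname{rank}(I-\mathcal P)\le\mathcal I_T/\log2.$$

Pad $\Xi$ with $D$ zero rows and write

$$W=\Xi+W_1+W_2.$$

Here $W_1$ consists of the rows $(\mathcal PZ_\tau)'$ followed by $\sqrt{n\lambda}(\boldsymbol\Psi')^{-1}$. The matrix $W_2$ collects three terms:

- the rows $((I-\mathcal P)Z_\tau)'$, of rank at most $CJ$;
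- the contribution of $\mu_t$, of rank at most $C_0$, because each column solves the recurrence in Assumption 2(b);
- the demeaning correction, of rank at most one.

Put $Q=\Xi'W_1/n$, $H=Q+Q'$, and $N=W_1'W_1/n$. Then $G_1=G_0+H+N+R$, with $\operatorname{rank}R\le2\operatorname{rank}W_2\le CJ$. Also,

$$E\operatorname{tr}N\le\operatorname{tr}(\mathcal PV)+e^{-\Lambda}\|\boldsymbol\Psi^{-1}\|_F^2\le CJ,\qquad\|H\|_F^2\le4\|G_0\|\operatorname{tr}N=O_p(J).$$

Thus Lemma 2 applies. The appended rows do not enter $Q$, and $\mathcal P$ is nonrandom, so $Q$ has the form required by Lemma 4.

Let $\rho_T=\sqrt P/T+\sqrt hJ\Lambda/P$. Since $\sqrt{hJ/(PT)}\le\rho_T$, Lemmas 2–4 give

$$\Phi_{G_1}(\phi,\psi)=\phi'\Delta\psi+O_p(\rho_T).$$

On the event $\|\Delta\|\le1/4$, we have $|\Phi_{G_0}(\phi,\phi)-1|\le C\|\Delta\phi\|$. Lemmas 2 and 3 therefore give

$$\Phi_{G_1}(\phi,\phi)=1+O_p\big(\sqrt{P/T}+\sqrt{hJ\Lambda/P}\big).$$

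By Lemma 5, a sum of $m$ distinct scores has variance at most $Cm$. Hence

$$\phi'\Delta\psi=\frac1n\sum_{t=p+1}^{p+n}\zeta_t=\frac1T\sum_{t=1}^T\zeta_t+O_p(\sqrt P/T),$$

and this quantity is $O_p(T^{-1/2})$. Finally,

$$T^{-1/2}\big(\sqrt{P/T}+\sqrt{hJ\Lambda/P}\big)\le\rho_T.$$

Substitution into (B.1) proves the theorem for random $p$. The result for the median follows from Section A.1. ∎

## Appendix C. Proof of Theorem 3.2

Assumption 3 implies $\sqrt T\rho_T\to0$ and $h/T=o(T^{-2\eta})$. It also implies $hJ\Lambda/P=o(\sqrt{h/T})=o(T^{-\eta})$. By Theorem 3.1, it remains to treat

$$\bar\zeta=T^{-1/2}\sum_{t=1}^T\zeta_t.$$

Its mean is zero, and its variance is $\Omega_h+o(1)$ by Lemma 5.

Each $\zeta_t$ is a $\psi$-weighted sum of products of two legs. The weight is determined by the distance between the legs. The $r$th cumulant of $\bar\zeta$ is $T^{-r/2}$ times a sum over partitions whose graph, defined as in Lemma 3, is connected (Brillinger, 1981, Theorem 2.3.2). Fix such a partition, with $m\le r$ blocks, and fix its offsets. One location has $O(T)$ values.

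If $m<r$, sum over the at most $r-2$ increments of a spanning tree and bound the other weights by one. This gives at most $\|\psi\|_1^{r-2}$.

If $m=r$, the graph is a cycle, so its increments satisfy one relation with coefficients $\pm1$. Sum freely over $r-2$ increments and apply Cauchy–Schwarz to the last two. This gives the same bound.

The $r$th cumulant is thus $O((h/T)^{r/2-1})$, which tends to zero for $r\ge3$. The method of moments gives $\bar\zeta/\Omega_h^{1/2}\xrightarrow{d}N(0,1)$. ∎

## Appendix D. Proof of Theorem 3.3

*Step 1: the residuals.* For $f\in\{\phi,\psi\}$, let $\hat e_f=W\gamma_f^{G_1}$. I first show that

$$\|\hat e_f-\Xi f\|^2/n=O_p(T^{-\eta/3}). \tag{D.1}$$

Put $A=I+(W-\Xi)'(W-\Xi)/n$. The sample version of (A.2), applied to $W_1+W_2$, gives $\log\det A=O_p(J\Lambda)$. Apply Lemma 1 to $I\preceq A$, and write $\gamma_f^A=f+g$. Since $g$ is orthogonal to $f$,

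$$\|g\|^2+\|(W-\Xi)(f+g)\|^2/n=\Phi_A(f,f)-1=O_p(hJ\Lambda/P)=O_p(T^{-\eta}).$$

Hence $\|W(f+g)-\Xi f\|^2/n=O_p(T^{-\eta})$.

By Lemmas 2 and 3, both $\|\Xi f\|^2/n$ and $\Phi_{G_1}(f,f)$ equal $1+O_p(T^{-\eta/3})$. The vector $\hat e_f$ is the least-squares residual of $W(f+g)$, so

$$\|W(f+g)-\hat e_f\|^2/n=\|W(f+g)\|^2/n-\Phi_{G_1}(f,f)=O_p(T^{-\eta/3}).$$

This proves (D.1).

Let $\hat\theta=O_p(T^{-1/2})$ denote the ratio (B.1). The two residual series in Algorithm 1 are the first $n$ entries of

$$(\Psi_0)_{aa}\sigma_h(\hat e_\psi-\hat\theta\hat e_\phi)\qquad\text{and}\qquad(\Psi_0)_{aa}\hat e_\phi.$$

Therefore $\hat\sigma_p/\sigma_h\xrightarrow{p}1$. The standardized residuals are within $O_p(T^{-\eta/6})$ of $u_t$ and $v_t$ in root mean square.

*Step 2: the long-run variance.* Clipping is 1-Lipschitz, and $u_t$ and $v_t$ have bounded moments of every order by Lemma 5. It follows that

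$$\Big(\frac1n\sum_t(\hat\zeta_t-\zeta_t)^2\Big)^{1/2}=O_p\big(T^{-\eta/6}\log T+\log^{-2}T\big).$$

Replacing $\hat\zeta_t$ by $\zeta_t$ in the $O(\log T)$ terms of $\hat\Omega_p$ thus changes it by $o_p(1)$.

For $0\le\ell<\log T$, expand $\operatorname{Cov}(\zeta_t\zeta_{t+\ell},\zeta_{t'}\zeta_{t'+\ell})$ in cumulants of the $u$'s and $v$'s. Every term has a cumulant that links the two products. Lemma 5 bounds the covariance by

$$\frac{C}{1+(|t-t'|-h-\ell)_+}.$$

Each sample autocovariance of $\zeta_t$ therefore has variance $O((h+\log T)/T)$. The bias from the kernel and the omitted end terms vanishes by Lemma 5. Hence $\hat\Omega_p-\Omega_h=o_p(1)$. Taking medians proves the consistency of $\hat\omega_h$, and Theorem 3.2 gives the coverage of Algorithm 1.

*Step 3: single lag lengths.* Let $t_p$ be the studentized error at lag length $p$, and put $t^*=\bar\zeta/\Omega_h^{1/2}$. We have shown that $t_p-t^*=o_p(1)$ for random $p$. For each fixed $p$ and each $\epsilon>0$, with $z=z_{1-\alpha/2}$,

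$$|\mathrm{cov}_p-\Pr(|t^*|\le z)|\le\Pr(|t_p-t^*|>\epsilon)+\Pr\big(\big||t^*|-z\big|\le\epsilon\big).$$

Average over $p$, let $T\to\infty$, and then let $\epsilon\to0$. ∎

## Appendix E. Proof of Theorem 3.4

Let $\rho=1-1/(2h)$. For $s\in[0,1/8]$, define $\theta$ and nonnegative $g,\chi$ by

$$1-\theta=(1-s)(1-\rho),\qquad g^2=\rho/\theta,\qquad\chi^2=(1-\rho)^2-g^2(1-\theta)^2.$$

Since $\rho\ge1/2$, we have $1-s\le g^2\le1$ and $0\le\chi^2\le3s(1-\rho)^2$. With i.i.d. standard normal shocks, set

$$X_t=g(\varepsilon_t-\theta\varepsilon_{t-1})+\chi\varepsilon_{t-T-1},\qquad(1-L)(1-\rho L)Y_t=X_t,\qquad Y_0=Y_{-1}=0.$$

Because $\chi<g(1-\theta)$, the moving average is invertible, so $\varepsilon_t$ is its standardized innovation.

*The law of the sample.* The vector $(X_1,\dots,X_T)$ is Gaussian. Its variance is $g^2(1+\theta^2)+\chi^2=1+\rho^2$, its first autocovariance is $-g^2\theta=-\rho$, and its other autocovariances are zero. The law of $(Y_1,\dots,Y_T)$ is therefore the same for all $s$. Taking $s=0$ shows that $EY_t^2\le T+T^2$.

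*The responses.* Up to order $z^T$,

$$\Psi(z)=\frac{g(1-\theta z)}{(1-z)(1-\rho z)},\qquad\text{so}\qquad\beta_j=1-s(1-\rho^j).$$

Thus $|\Psi_j|\le1$ and $|\Pi_j|\le5$, and Assumption 2 holds with $C_0=3$. Also $\sigma_h^2=\sum_{j=0}^{h-1}\beta_j^2\in[h/2,h]$. Since $\rho^h\le e^{-1/2}$, the values of $\beta_h$ at $s$ and at $0$ differ by at least $s/3$.

*The information.* Apply the triangular Toeplitz matrix of $(1-z)(1-\rho z)$ to a window of $Y$. The result is the window of $X$, except in its first two coordinates. Hence $Z_\tau$ is the triangular Toeplitz matrix of $\{g(1-\theta z)\}^{-1}$ applied to the sum of two vectors. The first is $(\chi\varepsilon_{\tau+i-T-1})_i$. The second is supported on two fixed coordinates and has polynomially bounded second moment.

The first vector contributes a second-moment matrix with trace at most

$$\frac{T\chi^2}{g^2(1-\theta^2)}\le\frac{3sT(1-\rho)}{(1-s)^2}\le\frac{2sT}h.$$

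The second contributes one of rank at most two. By (A.1) and (A.2),

$$\mathcal I_T\le4sT/h+C\log T.$$

Take $s=0$ and $s=\min\{1,hI/T\}/8$, and set $C_*=2C$. Both processes then have $\mathcal I_T\le I$. ∎

For the claim about slow decay, take $h=1$ and compare $s=0$ with $s=T^{1-2\delta}/8$. Treat the stationary series $X_t$ itself as the data. Both versions satisfy the conditions of Proposition 3.1(b) with fixed constants. Their samples have the same law, and their first responses $-\theta$ differ by $T^{1-2\delta}/16$. This exceeds $T^{-1/2}$ in order when $\delta<3/4$.

## Appendix F. Proof of Proposition 3.1

(a) The vector $Z_\tau$ is a fixed linear function of $s_\tau$, so $\operatorname{rank}V\le k$. Since $\|V\|\le T^C$, (A.1) gives the bound. For $j\ge1$,

$$\Psi_j=FA^{j-1}B,\qquad\Pi_j=-\Psi_0^{-1}F(A-B\Psi_0^{-1}F)^{j-1}B\Psi_0^{-1}.$$

By Schur triangularization, a bounded $k\times k$ matrix with spectral radius at most one has $j$th power of norm at most $C(1+j)^{k-1}$. Assumption 2(a) follows.

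(b) By (A.1), it suffices to bound $\operatorname{tr}V=E\|Z_\tau\|^2$. Block $i$ of $\boldsymbol\Psi Z_\tau$ is $\sum_{j>i}\Psi_j\varepsilon_{\tau+i-j}$, and $\|\boldsymbol\Psi^{-1}\|\le\sup_{|z|<1}\|\Pi(z)\|$. Alternatively, block $i$ of $Z_\tau$ is $-\sum_{j>i}\Pi_jY^*_{\tau+i-j}$, and $Y^*$ has bounded spectral density. Either hypothesis gives

$$\operatorname{tr}V\le C\sum_{i<T}(1+i)^{1-2\delta}\le CT^{2-2\delta}.$$

(c) The coefficients of $(1-z)^{\pm\nu_c}$ grow at most polynomially, so Assumption 2 is preserved. The filter is a composition of boundedly many filters that each act on one coordinate, with $\nu=\pm1$ or $\nu\in(0,1)$. It suffices to treat one of these. Call its coefficients $f_j$.

A window of $Y$ is the filtered window of $X$ plus the Hankel matrix $(f_{i+m})_{0\le i<w,\,1\le m\le T}$ applied to earlier values of $X$. Hence $Z_\tau(Y)-Z_\tau(X)$ equals this Hankel term multiplied by $\boldsymbol\Psi(Y)^{-1}$.

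For $\nu=\pm1$, the Hankel matrix has rank one. For $\nu\in(0,1)$, it has low numerical rank, a known property of moment matrices (Beckermann and Townsend, 2017). Here is a direct argument.

We have $f_j=E[U^j]$ with $U\sim\mathrm{Beta}(\nu,1-\nu)$. The map $i\mapsto E[U^{i+m}]$ is analytic and bounded by one for $\operatorname{Re}i>0$. On each range $2^r\le i<2^{r+1}$, its Taylor polynomial of degree $q$ about the midpoint has error at most $3^{-q}$. Taking $q=C\log T$ shows that the Hankel matrix is within any prescribed negative power of $T$ of a matrix of rank $O(\log^2T)$.

Thus $Z_\tau(Y)$ is the sum of three terms: $Z_\tau(X)$, a term whose second-moment matrix has rank $O(\log^2T)$ and norm at most $T^C$, and a term with second moment at most one. Inequality (A.2) completes the proof. ∎
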